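# Pentagram rigidity holds exactly when n − 2k divides k − 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schwartz conjectured that, for coprime $n$ and $k$ with $3\le k<n/2$, an $n$-gon whose whole orbit under the $k$-diagonal map is convex must be a Poncelet polygon. We decide this for every pair with $2\le k<n/2$: it is true if and only if $n-2k$ divides $k-1$.

## 1. Introduction

Let $2\le k<n/2$. The $k$-diagonal map on closed $n$-gons in $\mathbb{RP}^2$ is
$$T_k(P)_i=P_iP_{i+k}\cap P_{i+1}P_{i+k+1}.$$
A polygon is *convex* if it is strictly convex in some affine chart. It is *Poncelet* if it is inscribed in one conic and circumscribed about another. A *convex orbit* is a sequence $(P^j)_{j\in\mathbb Z}$ of convex $n$-gons with $P^{j+1}=T_k(P^j)$. Convex Poncelet polygons have convex orbits ([S1] for odd $n$; see also §7.1). Call $(n,k)$ *rigid* if every convex orbit consists of Poncelet polygons.

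**Pentagram Rigidity Conjecture** (Schwartz [S3, Conjecture 1.1]). *Every coprime pair with $3\le k<n/2$ is rigid.*

**Previous results.** Schwartz proved the assertion for $k=3$ and octagons with fourfold symmetry [S2], and then for $k=3$ and centrally symmetric octagons [S3]. He observed that rigidity fails when $n$ and $k$ are both even, and in [S2] conjectured it for all other pairs with $k\geq 3$. Izosimov [I1] proved a related theorem: a convex odd-gon that is projectively equivalent to its symmetrically labelled $T_2$-image is Poncelet. To my knowledge, the conjecture had not been decided for any pair $(n,k)$.

**Theorem 1.** *Let $2\le k<n/2$. The pair $(n,k)$ is rigid if and only if $n-2k$ divides $k-1$.*

So the conjecture holds, with no symmetry assumption, for $(7,3)$ and $(8,3)$, for all $(2k+1,k)$ and $(3k-1,k)$, and for $(2k+2,k)$ with $k$ odd. Rigidity fails whenever $n\ge 3k$, and also for pairs such as $(13,5)$. The first counterexample to the conjecture is $(10,3)$.

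**Method.** We start from the idea of Zou [Z], used there for spirals with $k=2,3$: if an orbit stays in one sign chamber of cross-ratios, conserved products force it to be precompact. We apply this to convex orbits for every $k$ coprime to $n$. Precompactness forces a monotone winding number to be constant. This turns the spectral curve into a conformal map between two slit half-planes. A comparison theorem for such maps gives rigidity, and opening an extra slit gives counterexamples.

The spectral problem is that of [GSTV, I2], and spectral curves are used to recognise Poncelet polygons in [I1]. Section 3 adapts sign-change arguments and cone criteria (compare [MS, BG]). Section 7.1 uses Baker–Akhiezer functions [MM] and their positivity on M-curves (compare [BCT]). We prove the versions we need.

**Notation.** Put $\mathbf i=\sqrt{-1}$, $\alpha=\pi/n$ and $\omega=e^{2\mathbf i\alpha}$. Let $\mathbb H$ be the upper half-plane. Sums and products over $i$ run over one period. Until §7.3 we assume $\gcd(n,k)=1$.

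We use Jacobi's classical description of Poncelet polygons.

**(J)** *Up to projective equivalence, the convex Poncelet $n$-gons are the regular $n$-gon and the polygons $[\theta_4(x_i):\theta_1(x_i):\theta_2(x_i)]$, where $x_i=x_0+2i\alpha$ is real and the nome lies in $(0,1)$.*

Indeed, the two conics are nested, so they can be normalised to $X^2+Y^2=1$ and $X^2+Y^2\operatorname{dn}^2h=\operatorname{cn}^2h$. Parametrise the first by $(\operatorname{cn}t,\operatorname{sn}t)$. The chord with parameters $t\pm h$ is $X\operatorname{cn}t+Y\operatorname{dn}h\operatorname{sn}t=\operatorname{cn}h$, which touches the second. The polygon closes after one turn when $2hn=4K$.

A *type* is a pair of integers $(m,\ell)$ with $0<m,\ell<n$ and $\ell\equiv km \pmod n$. Call it *low* if $\ell\le\beta(m)$, where
$$\beta(x)=\min\Big\{kx,\ n-\frac{n-2k}{n-2}(n-x)\Big\}.$$
The graph of $\beta$ is the broken line through $(0,0)$, $(2,2k)$, $(n,n)$.

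**Lemma 2.** *All types are low if and only if $n-2k$ divides $k-1$.*

*Proof.* Put $r=n-2k$, and let $0<k^*<n$ satisfy $kk^*=1+tn$. We always have $\ell\le km$. Using the symmetry $(m,\ell)\mapsto(n-m,n-\ell)$, all types are low exactly when $rm\le(n-2)\ell$ for all types.

Now $m\le k^*\ell$, with equality for the type $(k^*,1)$. So the condition is $rk^*\le n-2$. Since $rk^*\equiv-2\pmod n$, this means $rk^*=n-2$. Multiplying by $k$ gives $k-1=rt$. Conversely, if $k=rt'+1$, then $n=r(2t'+1)+2$ and $k^*=2t'+1$. ∎

## 2. Signs and compactness

Call an $n$-periodic sequence $V_i\in\mathbb R^3$ *positive* if $\det(V_i,V_{i'},V_{i''})>0$ whenever $i<i'<i''<i+n$. A polygon is convex exactly when it has a positive lift. If $V_i$ is positive, so is the dual sequence $V_i\times V_{i+1}$.

**Lemma 3.** *Let $P$ and $P'=T_kP$ be convex, and let $V$ be a positive lift of $P$. Then $P'$ has a positive lift $V'$ with*
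$$V'_i=a_iV_i+c_iV_{i+k}=b_iV_{i+1}+d_iV_{i+k+1},\tag{1}$$
*where $a_i,b_i,c_i,d_i$ and $e_i:=b_{i-1}c_i-a_id_{i-1}$ are positive.*

*Proof.* The vectors $W_i=V_i\times V_{i+k}$ represent the sides of $P'$. So $\epsilon_iW_i$ is positive for some signs $\epsilon_i$. We have
$$\det(W_i,W_{i+k},W_l)=\det(V_i,V_{i+k},V_{i+2k})\det(V_l,V_{l+k},V_{i+k}).$$
This is negative for $i<l<i+k$ and positive for $i+k<l<i+n$, just as for a positive sequence. Hence $\epsilon_i\epsilon_{i+k}\epsilon_l=1$ whenever $l\not\equiv i,i+k$. Since $n\ge5$, all $\epsilon_i$ equal $1$.

Thus $V'_i=W_i\times W_{i+1}$ is positive. Expanding this product in two ways gives (1) with positive coefficients. Finally, $V'_{i-1}\times V'_i$ equals both $e_iW_i$ and $\det(W_{i-1},W_i,W_{i+1})W_i$. ∎

Apply this along a convex orbit. Superscripts denote time, and primes denote the next time. Insert a parameter $\mu$ and consider scalar solutions of
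$$a_i\psi_i+\mu c_i\psi_{i+k}=b_i\psi_{i+1}+\mu d_i\psi_{i+k+1}=:\psi'_i.\tag{2}$$
Solving for $\psi$ gives
$$e_i\psi_i=c_i\psi'_{i-1}-d_{i-1}\psi'_i,\qquad e_i\mu\psi_{i+k}=b_{i-1}\psi'_i-a_i\psi'_{i-1}.\tag{3}$$
Comparing the two resulting expressions for $\mu\psi_{i+k+1}$ shows that $\psi'$ satisfies (2), with the same $\mu$ and with
$$(a'_i:b'_i:c'_i:d'_i)=\Big(\frac{a_{i+1}}{e_{i+1}}:\frac{b_i}{e_{i+1}}:\frac{c_{i+k+1}}{e_{i+k+1}}:\frac{d_{i+k}}{e_{i+k+1}}\Big).\tag{4}$$
Taking $\mu=1$ shows that these are the coefficients of $P'$. In particular $(\prod a_i:\prod b_i:\prod c_i:\prod d_i)$ is conserved.

Put $Z_*=\prod c_i/\prod d_i$. Some linear functional is positive on every $V_i$, hence on every $V'_i$. The first equation in (3) therefore gives $Z_*>1$.

The next lemma is our form of Zou's compactness argument.

**Lemma 4.** *The lifts of a convex orbit can be positively rescaled so that all $a^j_i,\dots,e^j_i$ lie in one compact subset of $(0,\infty)$.*

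*Proof.* Here "bounded" means bounded away from $0$ and $\infty$. Put
$$u_i=\frac{a_id_{i-1}}{b_{i-1}c_i}\in(0,1),\qquad v_i=\frac{a_{i+k}d_i}{b_{i+k}c_i}.$$
The product $U=\prod u_i<1$ is conserved, so $u_i\ge U$. From (4) and $e_i=b_{i-1}c_i(1-u_i)$ we get
$$v'_i=u_{i+k+1},\qquad u'_iv_i=u_{i+1}u_{i+k}\frac{(1-u_i)(1-u_{i+k+1})}{(1-u_{i+1})(1-u_{i+k})}.$$
So $v_i$ and the last fraction are bounded.

Let $S$ be the shift. On $n$-periodic sequences, the kernel of $(S-1)(S^k-1)$ consists of the constants. Applying this to $\log(1-u_i)$ shows that all ratios $(1-u_i)/(1-u_l)$ are bounded. Some $u_i$ is at most $U^{1/n}$, so every $1-u_i$ is bounded.

Rescale the lifts so that $a_i/b_i$ is independent of $i$. It is then independent of time. The bound on $v_i$ bounds $d_i/c_i$. The bound on $u_i$ then bounds $(a_i/c_i)/(a_{i-1}/c_{i-1})$. As $\prod a_i/c_i$ is conserved, $a_i/c_i$ is bounded. Also $a_{i+1}/b_i=a'_i/b'_i$ is constant. So the ratio of any two of the $a,b,c,d$ at one time is bounded. Multiply each $V^j$ by a scalar to make $a^j_0=1$. ∎

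A *bounded array* is an $n$-periodic family of coefficients, indexed by $j\in\mathbb Z$, that satisfies (4) and the bounds of Lemma 4. Any sequence of time shifts of a bounded array has a subsequence converging to a bounded array.

## 3. Sign changes

Let $\mathcal V_Z$ be the space of sequences with $f_{i+n}=Zf_i$. We identify it with $\mathbb C^n$, or with $\mathbb R^n$ when working with real sequences.

For real $Z\neq0$ and real $f\ne0$, a *signing* assigns signs to the zero entries, consistently with the multiplier $Z$. Let $\sigma^-(f)$ and $\sigma^+(f)$ be the least and greatest numbers of sign changes per period over all signings. They are lower and upper semicontinuous, respectively. Two consecutive zeros force $\sigma^-<\sigma^+$. For $Z>0$ both numbers are even, and $\sigma^+$ is at least the number of zeros in a period.

Fix $Z>0$ and consider real $f^j\in\mathcal V_Z$ satisfying
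$$f^j_i=\gamma^j_if^{j+1}_{i-1}-\delta^j_if^{j+1}_i,\tag{5}$$
with positive $n$-periodic coefficients. The first equation in (3) has this form.

**Lemma 5.** *If the $f^j$ are nonzero, then $\sigma^\pm(f^j)$ are nonincreasing in $j$, and $\sigma^+(f^{j+M})\le\sigma^-(f^j)$ for $M=(n+1)^2$.*

*Proof.* Multiplication by $(-1)^{i+j}$ replaces $\sigma^\pm$ by $n-\sigma^\mp$. It turns a backward step into $\chi_i=\gamma_i\chi'_{i-1}+\delta_i\chi'_i$.

Call signings of $\chi$ and $\chi'$ compatible if each $\chi_i$ has the sign of $\chi'_{i-1}$ or of $\chi'_i$. Interlacing the two sequences shows that $\chi$ then has no more sign changes than $\chi'$. Any signing of either sequence has a compatible signing of the other: give each zero the sign of the other sequence at the same index. Hence $\sigma^\pm(\chi)\le\sigma^\pm(\chi')$.

If $\chi'$ has no two consecutive zeros, all signings are compatible. In that case $\sigma^+(\chi)\le\sigma^-(\chi')$.

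A run of $l\ge2$ zeros in $\chi$ comes either from $l+1$ zeros of $\chi'$ or from $l+1$ strictly alternating entries. In the second case $\sigma^-$ drops strictly. To see this, give two consecutive zeros the sign opposite to that of the entry of $\chi'$ between them.

Among $n+1$ successive blocks of $n$ backward steps, some block has no drop of $\sigma^-$. Two consecutive zeros at the end of that block would force the sequence at its start to vanish. So the inequality $\sigma^+(\chi)\le\sigma^-(\chi')$ applies at the next step. ∎

**Lemma 6.** *Suppose the coefficients of (5) lie in a compact subset of $(0,\infty)$, and $\prod_i\gamma^j_i/\delta^j_i$ is a constant different from $Z$. Consider solutions defined for all $j\in\mathbb Z$.*

*(a) Those with $\sigma^-\le2$ at all times form, together with $0$, a vector space of dimension at most $3$. They have $\sigma^+\le2$ at all times.*

*(b) Those with $\sigma^+\ge2$ at all times form, together with $0$, a vector space.*

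*Proof.* The steps of (5) lie in a compact set of invertible maps of the same form. The closed cone $\mathcal C=\{\sigma^-\le2\}\cup\{0\}$ is forward invariant. By Lemma 5, $M$ steps send $\mathcal C\setminus0$ into the interior of $\mathcal C$.

Call a solution *good* if it lies in $\mathcal C$ at all times. By compactness there is $\epsilon>0$ such that, for every good $f$ and every $j$, the closed ball of radius $\epsilon|f^j|$ about $f^j$ lies in $\mathcal C$.

Take a subspace of maximal dimension in $\mathcal C$, use it as initial data at time $-J$, and pass to a limit as $J\to\infty$. This gives a space $E$ of good solutions of that maximal dimension.

Suppose $f\notin E$ is good. By maximality we can write $f=g+h$ with $g\in E$ and $h^0\notin\mathcal C$. Then $h^j\notin\mathcal C$ for $j\le0$, so
$$\operatorname{dist}(h^j,E^j)\ge\epsilon'|h^j|\quad(j\le0),\qquad\epsilon'=\epsilon/(1+\epsilon).$$
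Since $\mathcal C$ is closed and $h^0\notin\mathcal C$, there is a largest $t\ge1$ for which $g+th$ is good. But $|g^j+th^j|\ge\epsilon'|h^j|$ for $j\le0$. So $g+(t+\epsilon\epsilon')h$ lies in $\mathcal C$ for $j\le0$, and hence for all $j$. This contradiction shows that every good solution lies in $E$.

Lemma 5 gives $\sigma^+\le2$ on $E\setminus0$. So no nonzero element of $E$ has three zeros in a period, and $\dim E\le3$.

For (b), reverse time and use the closed cone $\{\sigma^+\ge2\}\cup\{0\}$. ∎

## 4. The spectral curve of a convex orbit

### 4.1 Slit data

Let $\overline\Omega$ be a compact connected bordered Riemann surface with interior $\Omega$ and boundary circles $O_0,\dots,O_g$, called *ovals*. A *slit datum* on it is a pair of holomorphic maps $z,w:\Omega\to\mathbb H$, meromorphic across the boundary, with these properties.

* Both map $O_0$ homeomorphically onto $\mathbb{RP}^1$. The zero $A$ and pole $B$ of $z$, and the zero $C$ and pole $D$ of $w$, occur in the order $A,C,D,B$.
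* On each other oval both are finite and nonzero, and $(\arg z,\arg w)=(m\alpha,\ell\alpha)$ for a type $(m,\ell)$.

The images $z(O_1),\dots,z(O_g)$ are radial segments. The number of $z$-preimages is constant on their complement in $\mathbb H$, and it equals one near $\mathbb R$. Since $z$ is open, it maps $\Omega$ conformally onto that complement. Counting boundary components shows that these *slits* are disjoint. Each oval traverses its slit once in each direction.

The datum is *closed* if

* some $p_0\in O_0$ has $z(p_0)=w(p_0)=1$, and
* $(w-\omega^k)/(z-\omega)$ is bounded near every point of $\overline\Omega$ where $z=\omega$.

We often use the following fact. A meromorphic function that maps $\Omega$ into $\mathbb H$ and is real on a boundary arc is strictly increasing along that arc, with nonzero derivative as a map to $\mathbb{RP}^1$.

### 4.2 The structure of the curve

Fix a bounded array. For $Z\ne Z_*$, equation (2) on $\mathcal V_Z$ is the eigenvalue problem for
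$$L(Z)=S^{-k}(dS-c)^{-1}(a-bS).$$
Substitute $Z=\zeta^n$, $\mu=\nu\zeta^{-k}$ and $\psi_i=\zeta^i\phi_i$, with $\phi$ periodic. At $\zeta=0$ the equation becomes $a_i\phi_i+\nu c_i\phi_{i+k}=0$. This has $n$ distinct nonzero eigenvalues $\nu$, with nowhere zero eigenvectors.

So for small $Z$ the eigenvalues of $L(Z)$ are $\nu(\zeta)\zeta^{-k}$, where $\nu$ is one analytic branch and $\zeta$ runs over the $n$-th roots of $Z$. They are distinct, and monodromy permutes them cyclically. Hence the characteristic polynomial is irreducible.

It defines a compact real Riemann surface $\Sigma$, the *spectral curve*. The function $Z$ has degree $n$ on $\Sigma$, with a single zero $A$ and, by the same argument at infinity, a single pole $B$. By (2)–(4), the characteristic polynomial is the same at all times. It is therefore also the same for limits of time shifts. For a polygon it depends only on the projective class.

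Let $\psi^j(p)$ be the eigenvector at time $j$, defined up to scale at every $p\in\Sigma\setminus\{A,B\}$ by continuity. The ratios $r^j_i=\psi^j_{i+1}/\psi^j_i$ are real meromorphic functions with a simple zero at $A$. For fixed $j$ they generate the function field, by (2) and $Z=\prod r_i$.

**Proposition 7.** *The set $\Omega=\{\operatorname{Im}r^j_i>0\}$ is independent of $i$ and $j$, and $\Sigma$ is its double. It carries a slit datum with*
$$z^n=Z,\qquad w=\mu z^k,\qquad\sum_i\arg r^j_i=n\arg z.\tag{6}$$

*Proof.* Call $p$ generic if $Z(p)$ is not real, $L(Z(p))$ has simple spectrum, and all $r^j_i$ are finite and nonreal on the fibre of $Z$ through $p$. Generic points are dense, even for several arrays simultaneously. Put
$$\Theta_j(p)=\sum_i|\operatorname{Arg}r^j_i(p)|.$$

*Step 1: $\Theta_j\ge\Theta_{j+1}$, and equality forces all $\operatorname{Im}r^j_i$ and $\operatorname{Im}r^{j+1}_i$ to have one sign.*

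Pass to $\chi_i=\gamma_i\chi'_{i-1}+\delta_i\chi'_i$ as in Lemma 5. This replaces $\Theta$ by $n\pi-\Theta$. Choose arguments $t'_i$ of $\chi'_i$ with $0<|t'_i-t'_{i-1}|<\pi$. Then $\chi_i$ has an argument $t_i$ strictly between $t'_{i-1}$ and $t'_i$. Therefore
$$n\pi-\Theta_j\le\sum|t_{i+1}-t_i|\le\sum|t'_{i+1}-t'_i|=n\pi-\Theta_{j+1}.$$
Equality forces $t'$ to be monotone. Then $t$ is monotone in the same direction, and its increments are principal arguments. This proves the claim.

*Step 2: the proposition holds if $\Theta_j(p)$ is independent of $j$ for a dense set of generic $p$.*

By Step 1 and openness of meromorphic maps, $\Omega$ is independent of $i$ and $j$. So if one $r_i(p)$ lies in $\mathbb{RP}^1$, all do. Since the $r_i$ generate the function field, such a point $p$ is real, with at most finitely many exceptions. There are no exceptions, because $r_i^{-1}(\mathbb{RP}^1)$ has no isolated points. Now $\Sigma\setminus\Sigma(\mathbb R)$ has at most two components. So $\Omega$ is one of them, and $\Sigma$ is its double.

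Define $z=\exp(\frac1n\sum\operatorname{Log}r_i):\Omega\to\mathbb H$. It satisfies $z^n=Z$ and is independent of $j$. On the boundary, away from $A$ and $B$, its argument lies in $\alpha\mathbb Z$ and is locally constant.

At $A$ the function $z$ has a simple zero, so its argument jumps between $0$ and $\pi$. Hence the oval $O_0$ through $A$ also contains $B$, and $z$ maps it homeomorphically onto $\mathbb{RP}^1$. On any other oval $\arg z=m\alpha$ with $0<m<n$, since a finite real function cannot increase all the way round a circle. On $O_0$ each $r^j_i$ has the sign of $z$, so it too maps $O_0$ homeomorphically onto $\mathbb{RP}^1$.

Next, by (3),
$$s_i:=\frac{\mu\psi_{i+k}}{\psi_i}=\frac{b_{i-1}r'_{i-1}-a_i}{c_i-d_{i-1}r'_{i-1}}.$$
Since $e_i>0$, this maps $\Omega$ into $\mathbb H$. The identity $s_ir_{i+k}=r_is_{i+1}$ then holds for principal logarithms. So $\operatorname{Log}s_i-\sum_{l=0}^{k-1}\operatorname{Log}r_{i+l}$ is a logarithm of $\mu$ that does not depend on $i$. Averaging over $i$ gives
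$$w:=\mu z^k=\exp\Big(\frac1n\sum\operatorname{Log}s_i\Big)\in\mathbb H.$$

On $O_0$, each $s_i$ has one simple zero followed by one simple pole, both in the arc $0<z<\infty$. On that arc $s_i/\mu$ is finite and positive. So these points $C,D$ do not depend on $i$, and $w$ has the required behaviour on $O_0$.

Suppose $\mu=0$ or $\infty$ at a point other than $A,B$. Then (2) gives $a_i\psi_i=b_i\psi_{i+1}$ for all $i$, or $c_i\psi_{i+k}=d_i\psi_{i+k+1}$ for all $i$. All $r_i$ are then positive, so the point lies on $O_0$. On the other ovals, therefore, $\mu$ is real, finite and nonzero. This gives $\arg w=\ell\alpha$ with $\ell\equiv km\pmod n$, and $0<\ell<n$ by coprimality.

*Step 3: the hypothesis of Step 2 always holds.*

By Step 1 the limits $\Theta_{-\infty}(p)\ge\Theta_{+\infty}(p)$ exist. Choose limit arrays along $j\to-\infty$ and along $j\to+\infty$. Let $p$ be generic for all three arrays. Eigenvectors of simple eigenvalues vary continuously. So for the two limit arrays, $\Theta$ is constant in time, with values $\Theta_{-\infty}(p)$ and $\Theta_{+\infty}(p)$.

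Step 2 applies to both limit arrays. For each of them, $z$ is a conformal map onto a slit half-plane. Extended by conjugation, it identifies a generic fibre of $Z$ with the $n$-th roots of $Z$. So $\Theta_{-\infty}$ and $\Theta_{+\infty}$ have the same sum over the fibre, namely $n\sum_{\zeta^n=Z}|\operatorname{Arg}\zeta|$. They are therefore equal, and $\Theta_j(p)$ is constant. ∎

### 4.3 Closedness

Now suppose the array comes from a convex orbit. Let $E\subset\mathcal V_1$ be the span of the three coordinates of $V^0$. By convexity and Lemma 6(a), $E$ consists exactly of the initial values of solutions with $\sigma^-\le2$ at all times, together with $0$.

For $Z>0$, the point $Z^{1/n}\omega$ lies in $z(\Omega)$, or in the interior of a slit, or at the end of a slit. It accordingly determines two points of $\Sigma$ over $Z$: a conjugate pair, two points of an oval, or one ramification point counted twice.

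Local monodromy preserves this pair of sheets. So the span of their eigenvectors at time $j$ extends to an analytic family of planes $\Pi^j(Z)\subset\mathcal V_Z$, defined near the positive axis. These planes are real for real $Z$.

**Proposition 8.** *The slit datum of a convex orbit is closed, and $E=\mathbb R\psi^0(p_0)\oplus\Pi^0(1)$. For $Z>0$, no nonzero real vector in $\Pi^0(Z)$ has two consecutive zeros.*

*Proof.* We first show that $\sigma^-\le2\le\sigma^+$ for all nonzero real vectors in $\Pi^j(Z)$. This condition is closed, so we may exclude finitely many $Z$.

For a conjugate pair with $p\in\Omega$, the argument of $\psi^j_i(p)$ increases in steps less than $\pi$, with total $2\pi$ by (6). So every nonzero vector of the real plane has two sign changes.

For a point of an oval with $m=2$, equation (6) says that exactly two of the $r^j_i$ are negative, except at finitely many points. So $\sigma^-(\psi^j)\le2\le\sigma^+(\psi^j)$ on the whole oval, for every $j$. Lemma 6 extends these inequalities to linear combinations.

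Recursion (5) maps $\Pi^{j+1}(Z)$ to $\Pi^j(Z)$. It does so bijectively, since a nonzero vector in its kernel has $\sigma^+=0$. Lemma 5 now gives $\sigma^-=\sigma^+=2$ on these planes. This proves the last assertion, and also that $\Pi^0(1)\subset E$.

Let $p_0\in O_0$ have $z=1$. Its eigenvector has one sign at all times, so it lies in $E\setminus\Pi^0(1)$. By (1), $L(1)$ is the identity on $E$. Hence $\mu(p_0)=1$, and
$$L(Z)|_{\Pi^0(Z)}=I+(Z-1)L_1(Z)\tag{7}$$
with $L_1$ analytic near $Z=1$. So $\mu=1+O(Z-1)$ on both sheets, and the datum is closed. ∎

## 5. A comparison theorem

### 5.1 The model data

For $0<\tau<\infty$, use theta functions with nome $e^{-2\tau}$, and let $\Omega_\tau=\{0<\operatorname{Im}u<\tau\}/\pi\mathbb Z$. For $0<s<\pi/2$ put
$$h_s(u)=\frac{\theta_1(s+u)}{\theta_1(s-u)},\qquad\text{so that}\qquad h_s(x+\mathbf i\tau)=e^{\mathbf i(\pi-2s)}\frac{\theta_4(s+x)}{\theta_4(s-x)}.$$
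The function $\arg h_s$ is single-valued, bounded and harmonic. On the bottom circle it equals $0$ on $(-s,s)$ and $\pi$ elsewhere. On the top circle it is constant, and equal to its mean $\pi-2s$ over horizontal circles.

Put $s_z=\pi/2-\alpha$ and $s_w=\pi/2-k\alpha$. Then $z=h_{s_z}$ and $w=h_{s_w}$ form a closed datum with one slit, of type $(2,2k)$. Here $p_0=0$, and $(z,w)=(\omega,\omega^k)$ at $p_-=\mathbf i\tau$ and at $p_+=\pi/2+\mathbf i\tau$. Write $w=F_\tau(z)$.

For $\tau=\infty$, replace $\theta_1$ by $\sin$ and add the point $\mathbf i\infty$. This gives a closed datum with no slit, and $F_\infty$ is a Möbius map. We call the data with $0<\tau\le\infty$ the *models*.

**Lemma 9.**

*(a) The slit of a model with $\tau<\infty$ is $[\lambda^{-1},\lambda]\,\omega$ for some $\lambda>1$, and every $\lambda>1$ occurs.*

*(b) In every model, $\arg w\ge\alpha\,\beta(\arg z/\alpha)$.*

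*(c) For $\tau<\infty$, the only two distinct points of the top circle with the same $(z,w)$ are $p_-$ and $p_+$. The slope $d\log w/d\log z$ has different values at these points.*

*Proof.* (a) The symmetry $u\mapsto-\bar u$ sends $z$ to $1/\bar z$, which gives the form of the slit. The conformal modulus of $\mathbb H\setminus[\lambda^{-1},\lambda]\omega$ is strictly monotone in $\lambda$. So, given $\lambda$, choose $\Omega_\tau$ with that modulus.

(b) By symmetry and continuity, assume that $\tau<\infty$ and that $u$ lies in the open rectangle $R$ with corners $0,\pi/2,p_+,p_-$. Differentiating in $s$ gives
$$\arg h_s(u)=\int_s^{\pi/2}\kappa=\pi-\int_0^s\kappa,$$
where
$$\kappa(t)=-\operatorname{Im}G(t),\qquad G(t)=\frac{\theta_1'}{\theta_1}(u+t)+\frac{\theta_1'}{\theta_1}(u-t).$$
The function $G$ is even and elliptic, with simple poles at $\pm u$. So it is a Möbius function of $\wp(t)$, and it maps $\partial R$ homeomorphically onto a circle. Thus $\kappa$ has exactly one local minimum on $\partial R$.

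The harmonic function $H(v)=-\operatorname{Im}(\theta_1'/\theta_1)(v)-\operatorname{Im}v/\tau$ is odd and doubly periodic. It is a positive Poisson kernel of $\Omega_\tau$. Now
$$\kappa(t)-2\operatorname{Im}u/\tau=H(u+t)+H(u-t),$$
which is positive on the bottom side of $R$ and negative on the top side. So the minimum is not on the bottom side. Hence $\kappa$ first increases and then decreases on $[0,\pi/2]$, either part possibly being empty.

Let $\kappa_1,\kappa_2,\kappa_3$ be its averages over $[0,s_w]$, $[s_w,s_z]$, $[s_z,\pi/2]$. Then $\kappa_2\ge\min(\kappa_1,\kappa_3)$. If $\kappa_2\ge\kappa_3$, then $\arg w\ge k\arg z$. If $\kappa_2\ge\kappa_1$, then $\pi-\arg w\le(s_w/s_z)(\pi-\arg z)$. Since $s_w/s_z=(n-2k)/(n-2)$, either inequality gives (b).

(c) For real $t$, consider $f_t=\log|w|-t\log|z|$ on the top circle. It is odd about both $p_-$ and $p_+$. Its derivative is the restriction of a nonzero elliptic function with at most four simple poles. By Rolle's theorem, $f_t$ has at most four zeros counted with multiplicity.

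A second coincident pair, its mirror image, and $p_\pm$ would give six zeros of a suitable $f_t$. Equal slopes at $p_\pm$ would give two triple zeros. ∎

### 5.2 Comparison

**Theorem 10.** *A closed slit datum whose slits all have low type is isomorphic to a model.*

*Proof.* If $\omega$ is interior to a slit, use Lemma 9(a) to choose $\tau$ so that the model slit is contained in that slit and shares an endpoint with it. Otherwise take $\tau=\infty$. Define
$$\Phi=F_\tau(z)/w\quad\text{on }\Omega.$$
This extends continuously to $\overline\Omega$, with values in the Riemann sphere.

On $O_1,\dots,O_g$, the function $\Phi$ is finite and nonzero. There $\operatorname{Im}\Phi\ge0$, by Lemma 9(b) and lowness. On $O_0$ it is real and meromorphic, and $\Phi(p_0)=1$. Its only possible zeros are the zero of $F_\tau(z)$ and the pole of $w$. These lie on opposite sides of $p_0$ in the arc $z>0$. So $\Phi$ has at most two zeros, and they are simple.

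Suppose $\Phi$ is not constant. It is proper over the lower half-plane. Looking near the value $0$, its degree $N$ there is the number of zeros at which $\Phi$ decreases along $O_0$.

Call a point of $\overline\Omega$ *marked* if each of its neighbourhoods contains a solution of $\Phi=1-\mathbf i\epsilon$ in $\Omega$ for all small $\epsilon>0$. There are at most $N$ marked points. On an arc where $\Phi$ is real and analytic, every zero of $\Phi-1$ is marked unless it is simple and increasing.

The oval $O_0$ already contains $N$ marked points. If $N=2$, then $\Phi:O_0\to\mathbb{RP}^1$ has degree $-2$, so it crosses $1$ downwards at least twice. If $N=1$, its degree is at most $0$. Since it attains the value $1$, the solutions of $\Phi=1$ cannot all be simple and increasing.

We now find a marked point outside $O_0$. There are three cases.

1. *$\omega\in z(\Omega)$.* By closedness, $\Phi=1$ at an interior point. That point is marked.

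2. *$\omega$ is an endpoint of a slit.* Then $\Phi-1=O(z-\omega)$ vanishes to order at least two at the corresponding boundary point. If the order exceeds two, the image of a half-disc covers all directions from $1$. If the order is two, it covers all directions except possibly that of the boundary. That direction is not $-\mathbf i$, since $\operatorname{Im}\Phi\ge0$ on the oval. So the point is marked.

3. *$\omega$ is interior to a slit.* Join its two preimages by the arc of the oval that passes through the shared endpoint. On this arc $\Phi$ is analytic and real, and it equals $1$ at both ends. The zeros of $\Phi-1$ on the arc cannot all be simple and increasing. So one of them is marked.

In each case there are more than $N$ marked points, a contradiction. Thus $w=F_\tau(z)$.

Finally, suppose some piece of a slit lay outside the model slit. By analytic continuation, $\arg F_\tau$ would equal $\ell\alpha<\pi$ along a ray all the way to $0$ or to $\infty$. But $F_\tau(0)$ and $F_\tau(\infty)$ are negative. So the two slit domains coincide. ∎

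## 6. Rigidity when n − 2k divides k − 1

**Lemma 11.** *Let $\psi_i$ be meromorphic functions on the double of a model $\Omega_\tau$, $\tau<\infty$. Suppose $\psi_{i+1}/\psi_i$ has divisor $A-B+q_{i+1}-q_i$, with all $q_i$ on the top circle. Then, after rescaling the three coordinates, $[\psi_i(p_0):\psi_i(p_-):\psi_i(p_+)]$ is the polygon in (J) with $x_0=\mathbf i\tau-q_0$.*

Here and below, the vector $\psi(p)$ is evaluated after removing a common zero or pole.

*Proof.* Abel's theorem gives $q_i=\mathbf i\tau-x_i$ with $x_i=x_0+2i\alpha$. Up to a common factor and a constant for each $i$, we therefore have $\psi_i(u)=z(u)^i\theta_4(u+x_i)$. Now use $\theta_4(x+\mathbf i\tau)=\mathbf ie^{\tau/2}e^{-\mathbf ix}\theta_1(x)$ and $z(p_\pm)=\omega$. The three coordinates are constant multiples of $\theta_4(x_i)$, $\theta_1(x_i)$, $\theta_2(x_i)$. ∎

Suppose $n-2k$ divides $k-1$, and take a convex orbit. By Proposition 8, Lemma 2 and Theorem 10, its slit datum is a model. We show that $P^0$ is Poncelet.

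If $\tau=\infty$, then $O_0$ is the only oval. So each $r_i$ has degree one and is a positive multiple of $z$. By Proposition 8, after rescaling the lifts, $E$ is spanned by $1$, $\cos2i\alpha$ and $\sin2i\alpha$. Thus $P^0$ is projectively regular.

Let $\tau<\infty$, and let $p,p'$ be the two preimages of an interior point of the slit. We claim that $\psi(p)$ and $\psi(p')$ are independent.

If that point is not $\omega$, then $\mu(p)\ne\mu(p')$ by Lemma 9(c). A vector solving (2) for two values of $\mu$ would force $\prod a_i/b_i=Z=\prod c_i/d_i$, contradicting $U<1$. If the point is $\omega$, then (7) shows that $\psi(p_\pm)$ are eigenvectors of $L_1(1)$ with eigenvalues $(d\mu/dZ)(p_\pm)$. These differ by Lemma 9(c). This proves the claim.

By Proposition 8, the pair $(f_i,f_{i+1})$ gives coordinates on the plane $\Pi^0(Z)$. Hence $r_i(p)\ne r_i(p')$. As $z$ runs along the slit, these two values move in opposite directions round $\mathbb{RP}^1$. They agree at the two ends and nowhere in between. So $r_i$ has degree one on the top oval.

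Let $q_i$ be its pole there. No two consecutive entries of $\psi$ vanish on this oval, so the zero of $r_i$ there is $q_{i+1}$. Therefore
$$\operatorname{div}r_i=A-B+q_{i+1}-q_i.$$
The vectors $\psi(p_0),\psi(p_-),\psi(p_+)$ span $E$. By Lemma 11 and (J), $P^0$ is Poncelet. The same argument applies at every time, so $(n,k)$ is rigid. ∎

## 7. Counterexamples in all other cases

### 7.1 From slit data to polygons

**Proposition 12.** *Suppose a closed slit datum has $\omega$ in the interior of a slit. Then its double $\Sigma$ is the spectral curve of a convex orbit.*

*Proof.* The functions $Z=z^n$ and $\mu=w/z^k$ are real on the boundary. They extend to $\Sigma$, with
$$\operatorname{div}Z=n(A-B),\qquad\operatorname{div}\mu=C-D-k(A-B).$$
The genus of $\Sigma$ is $g$. Let $\mathcal T=O_1\times\dots\times O_g$, viewed as a compact set of divisors.

Let $\mathcal D\in\mathcal T$, and let $N$ be a divisor of degree zero supported on $O_0$. Riemann–Roch gives a nonzero real function $f$ with
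$$\mathcal D':=\operatorname{div}f-N+\mathcal D\ge0.$$
The divisor of a real function has even degree on each oval. So $\mathcal D'$ meets each of $O_1,\dots,O_g$. As it has degree $g$, it lies in $\mathcal T$. The function $f$ is unique up to scale, since otherwise we could make $\mathcal D'$ meet $O_0$. Because these spaces of functions all have dimension one, $f$ depends continuously on $\mathcal D$, up to scale.

Fix $\mathcal D$. Let $\psi^j_i$ be the function for $N^j_i=i(A-B)+j(A-D)$, normalised to equal $1$ at $p_0$. Note that $p_0$ lies between $C$ and $D$. Uniqueness gives $\psi^j_{i+n}=Z\psi^j_i$.

The ratio $r=\psi^j_{i+1}/\psi^j_i$ has divisor $A-B+\mathcal D''-\mathcal D'$, with $\mathcal D',\mathcal D''\in\mathcal T$. Each oval containing a pole contains exactly one, and so covers $\mathbb{RP}^1$. These ovals exhaust the degree of $r$. Since $r$ is real on every oval, every oval must contain a pole and map bijectively onto $\mathbb{RP}^1$, and $r$ is real nowhere else. It sends $A,p_0,B$ to $0,1,\infty$, so $r(\Omega)\subset\mathbb H$. Equation (6) follows from $\prod r_i=z^n$ and the values at $p_0$.

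If $N$ has degree $-1$ and is supported on $O_0$, the functions with divisor at least $N-\mathcal D$ form a space of dimension at most two. For $N=N^j_i-D$, this space contains $\psi_i$, $\mu\psi_{i+k}$, $\psi'_{i-1}$ and $\psi'_i$. The first two are independent, and so are the last two. This yields relations (2) with real periodic coefficients, and also
$$\psi_i=\gamma_i\psi'_{i-1}-\delta_i\psi'_i.$$

Evaluating at $p_0$ gives $\gamma_i-\delta_i=1$. Since $\psi_i/\psi'_{i-1}$ vanishes at $D$, we get $\gamma_i/\delta_i=r'_{i-1}(D)\in(1,\infty)$. Thus $\gamma_i,\delta_i>0$ and $\prod\gamma_i/\delta_i=Z(D)>1$. The value $r(D)$ is a continuous function of $\mathcal D'\in\mathcal T$. So all these coefficients lie in a compact subset of $(0,\infty)$, and Lemma 6 applies with $Z=1$.

Let $p_\pm$ be the two points with $z=\omega$. At $p_0$ and $p_\pm$ we have $Z=\mu=1$. Put
$$V^j_i=\big(\psi^j_i(p_0),\psi^j_i(p_-),\psi^j_i(p_+)\big).$$
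By (6), the last two coordinates satisfy $\sigma^-\le2\le\sigma^+$ at all times. They are independent because $r_i(p_-)\ne r_i(p_+)$. By Lemma 6(b), their span does not contain the first coordinate, which is the constant $1$.

By Lemma 6(a), every nontrivial combination of the three coordinates has $\sigma^+\le2$. So no three of the points $P^j_i=[V^j_i]$ are collinear, and each edge has all other vertices on one side. Hence $P^j$ is convex. Relation (2) with $\mu=1$ gives $P^{j+1}=T_kP^j$.

Finally, $(Z,\mu)$ maps $\Sigma$ onto the spectral curve of this orbit. It is an isomorphism, because $Z$ has degree $n$ on both curves. ∎

Apply this construction to the models. By Lemma 11 it produces every nonregular polygon in (J). So those polygons have convex orbits and spectral curves of genus one. The regular polygon has constant coefficients and eigenvectors $\psi_i=\zeta^i$, so its curve is rational. Consequently, **a convex orbit whose spectral curve has genus two is not Poncelet.**

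### 7.2 Opening a second slit

**Proposition 13.** *If the type $(m,\ell)$ is not low, there is a closed datum with exactly two slits, of types $(2,2k)$ and $(m,\ell)$, such that $\omega$ is interior to the first.*

*Proof. Step 1: choose the model.* Consider $\Psi=(\arg z,\arg w)/\alpha$ on the rectangle $R$ of Lemma 9. Near the bottom side, its values approach the two segments joining $(0,0)$, $(0,n)$, $(n,n)$. On the top side it equals $(2,2k)$.

As $\tau\to0$, the images of the vertical sides converge to the segments joining $(0,0)$, $(2,2k)$, $(n,n)$. Indeed, the top and bottom boundary values are constant within a fixed distance of either side. A bounded harmonic function in a thin strip is then close to their linear interpolation.

The point $(m,\ell)$ is interior to the quadrilateral formed by these four segments. Fix a small $\tau$. Then there is a closed rectangle $R'\subset R$ such that $\Psi(\partial R')$ has winding number $\pm1$ about $(m,\ell)$.

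*Step 2: make a hole.* Take $(s,s',\epsilon)$ near $(s_z,s_w,0)$ and $v\in R'$. Remove from $\Omega_\tau$ the closed disc of small radius $\rho$ about $v$.

Define $\arg z$ as the bounded harmonic function with the following boundary conditions. It equals $0$ on $(-s,s)$ and $\pi$ on the rest of the bottom. On each of the other two circles it is constant and has zero flux. Define $\arg w$ in the same way from the interval $(\epsilon-s',\epsilon+s')$.

By Hopf's lemma, a nonconstant harmonic function cannot attain an extremum on a circle where it is constant with zero flux. This gives uniqueness of the boundary constants, and hence their existence by linear algebra. It also places the constants and all interior values in $(0,\pi)$. Zero flux makes the harmonic conjugates single-valued. We obtain maps $z,w$ into $\mathbb H$, normalised by $z(0)=w(\epsilon)=1$, which depend continuously on the parameters.

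The difference $\arg z-\arg h_s$ is bounded, vanishes on the bottom, and is constant with zero flux on the top. As $\rho\to0$, every limit of it extends across $v$, and so is zero. Thus $z\to h_s(u)$, and likewise $w\to h_{s'}(u-\epsilon)$, uniformly in the parameters. By reflection, the convergence includes derivatives at the top and bottom. By the maximum principle, the arguments on the small circle converge to $\arg h_s(v)$ and $\arg h_{s'}(v-\epsilon)$. We use these limits as the definitions for $\rho=0$.

*Step 3: measure the failure of closedness.* In the model, the image of the top circle under $(\log|z|,\log|w|)$ crosses itself transversally at the origin, by Lemma 9(c). This crossing persists, at a point $(X,Y)$ depending continuously on the parameters.

Let $p_0$ be the point of the bottom circle where $\log z=X$, and put
$$\Delta=Y-\log w(p_0).$$
Suppose $\Delta=0$ and the top circle has type $(2,2k)$. Then $e^{-X}z$ and $e^{-Y}w$ satisfy both closedness conditions, and $\omega$ is interior to the slit.

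Consider $\rho=0$ and $(s,s')=(s_z,s_w)$. The symmetry $u\mapsto-\bar u$ shows that $\Delta$ is odd in $\epsilon$. If $\Delta=0$, Theorem 10 says that the resulting datum is a model. An isomorphism of cylinders preserving the bottom is a translation, and in a model the arcs $AB$ and $CD$ have the same midpoint. So $\Delta\ne0$ for small $\epsilon\ne0$.

*Step 4: a degree argument.* Define
$$\mathcal F_\rho(s,s',\epsilon,v)=\big(\arg z|_{\rm top},\ \arg w|_{\rm top},\ \Delta,\ \arg z|_{\rm hole},\ \arg w|_{\rm hole}\big)\in\mathbb R^5.$$
We want the value $y=\alpha(2,2k,0,m,\ell)$. Choose a small $\epsilon_0>0$, and then small closed intervals $I,I'$ centred at $s_z,s_w$. Work on the box $I\times I'\times[-\epsilon_0,\epsilon_0]\times R'$.

The first two components of $\mathcal F_0$ are $\pi-2s$ and $\pi-2s'$. Deform the third component by moving $(s,s')$ to $(s_z,s_w)$. Deform the last two by moving $(s,s',\epsilon)$ to $(s_z,s_w,0)$. By Steps 1 and 3, this homotopy avoids $y$ on the boundary of the box, and it ends at a product map of degree $\pm1$ over $y$.

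Since $\mathcal F_\rho\to\mathcal F_0$ uniformly, $\mathcal F_\rho$ attains $y$ for all small $\rho>0$. This gives the required datum. ∎

If $\gcd(n,k)=1$ and $n-2k$ does not divide $k-1$, Lemma 2 supplies a type that is not low. Propositions 13 and 12 then give a convex orbit whose spectral curve has genus two. So $(n,k)$ is not rigid.

### 7.3 Pairs that are not coprime

Let $d=\gcd(n,k)>1$. Then $d$ divides $n-2k$ but not $k-1$, so we must show that $(n,k)$ is not rigid. We use the classical periodicity of pedal polygons [St].

Take a nonregular polygon in $\mathbb C$, close to the regular $n$-gon centred at $O=0$, with $P_{i+d}=\omega^dP_i$. The foot of the perpendicular from $O$ to $P_iP_{i+k}$ is $M_i=\frac12(1+\omega^k)P_i$. So $M$ is similar to $P$, and the points $O,M_i,P'_i,M_{i+1}$ are concyclic.

Put $\xi_i=\angle OP_iP_{i+1}$ and $\eta_i=\angle OP_{i+1}P_i$. The inscribed angle theorem gives
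$$\xi'_i=\xi_i,\qquad\eta'_i=\eta_{i+1}.$$
These angles are $d$-periodic in $i$, so $T_k^dP$ is similar to $P$. If $P$ is close enough to regular, its first $d$ iterates are convex. Its whole orbit is then convex.

If $P$ were Poncelet, both conics would be invariant under a rotation of order $n/d\ge3$. They would be concentric circles, and $P$ would be regular. So $P$ is not Poncelet. This completes the proof of Theorem 1. ∎
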